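\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{tma}{Theorem}
\newtheorem{lma}[tma]{Lemma}
\newtheorem{prop}[tma]{Proposition}
\newtheorem{cor}[tma]{Corollary}
\newtheorem*{tmaA}{Theorem A}
\newtheorem*{lmaB}{Lemma B}
\newtheorem*{tmaC}{Theorem C}

\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\Pk}{\mathcal P}
\newcommand{\F}{\mathcal F}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}

\begin{document}

\title[Homotopy classes of holomorphic mappings]{Homotopy classes of holomorphic mappings between Riemann surfaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which continuous mappings from a bordered Riemann surface to a hyperbolic one are homotopic to holomorphic mappings. The condition is the positivity of a Pick matrix whose nodes lie over the critical points of the Green function.
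\end{abstract}

\maketitle

\section{Introduction.}

\noindent Let $X=\D/\Gamma$ and $Y=\D/\Lambda$ be hyperbolic Riemann surfaces, and let $\beta$ be the hyperbolic distance of curvature $-1$ in the unit disc $\D$. A continuous mapping $h:X\to Y$ lifts to a mapping $\tilde h:\D\to\D$, and there is a homomorphism $\rho:\Gamma\to\Lambda$ for which $\tilde h$ is \emph{equivariant}, that is,
$$\tilde h\circ\gamma=\rho(\gamma)\circ\tilde h,\qquad\gamma\in\Gamma.$$
It is a classical problem to decide whether $h$ is homotopic to a holomorphic mapping. If it is, then by Schwarz's Lemma
\begin{equation}\label{lengths}
\ell_Y(h(\alpha))\le\ell_X(\alpha)
\end{equation}
for every closed curve $\alpha$, where $\ell$ is the infimum of the hyperbolic lengths in a free homotopy class. For annuli this condition is also sufficient, a case which goes back to M.~Schiffer \cite{Sch}. H.~Landau and R.~Osserman \cite{LO} obtained other necessary conditions from bounded harmonic functions. M.~Fortier Bourque \cite{FB}, strengthening a result of M.~Masumoto \cite{Ma1}, proved that (\ref{lengths}) is not sufficient in general, even if $h$ is a homeomorphism which shortens all closed geodesics by a fixed factor.

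\medskip

\noindent The corresponding problem for injective mappings has been solved. Building on work of M.~Ioffe, J.~Kahn, K.~Pilgrim and D.~Thurston \cite{KPT} described the homotopy classes of conformal embeddings by means of extremal lengths. Without injectivity extremal length is no longer monotone, and only partial results have been available. The case in which $X$ is a once-holed torus is studied in \cite{Ma2}. In connection with the failure of Gromov's Oka principle, B.~J\"oricke \cite{Jo} asks what prevents a mapping into $\C\setminus\{-1,1\}$ from being homotopic to a holomorphic one, and she finds necessary conditions when the source is a finite open Riemann surface. We know of no earlier condition which is both necessary and sufficient for general bordered $X$ and hyperbolic $Y$. We give one here.

\medskip

\noindent Let $\pi:\D\to X$ be the covering map and $p=\pi(0)$. The surface $X$ is called \emph{regular} if it has a Green function $G$ with pole at $p$ and the sets $\{G\ge t\}$, $t>0$, are compact. Interiors of compact bordered surfaces are regular, and so are the plane domains, of any connectivity, which are regular for the Dirichlet problem. Let $Z\subset\D$ be the set of zeros of the meromorphic function $\partial(G\circ\pi)/\partial z$, and let $\nu(c)$ be the multiplicity of $c\in Z$. Thus $Z$ consists of the points lying over the critical points of $G$. If there are none, all the sets $\{G>t\}$ are discs and $X$ is simply connected. We exclude this trivial case.

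Pick one point $c_j$ in each orbit of $\Gamma$ in $Z$. If all the critical points are simple, then to each family $w=(w_j)$ of points of $\D$ we associate the matrix
$$\Pk(w)=\left(\frac{1-\rho(\gamma)(w_j)\,\overline{\rho(\eta)(w_k)}}{1-\gamma(c_j)\,\overline{\eta(c_k)}}\right)_{(\gamma,j),(\eta,k)},\qquad\gamma,\eta\in\Gamma.$$
In general $w_j$ will be the jet of order $\nu(c_j)-1$ at $c_j$ of a holomorphic germ with values in $\D$. We denote this germ also by $w_j$, set $W=\rho(\gamma)\circ w_j\circ\gamma^{-1}$ near $\gamma(c_j)$, and let $\Pk(w)$ be the matrix with entries
\begin{equation}\label{pick}
\frac{\partial^{a+b}}{\partial z^a\,\partial\bar\zeta^{\,b}}\ \frac{1-W(z)\overline{W(\zeta)}}{1-z\bar\zeta},\qquad z,\zeta\in Z,\quad 0\le a<\nu(z),\quad 0\le b<\nu(\zeta).
\end{equation}
An infinite matrix is called positive semidefinite if all its finite principal submatrices are.

\begin{tma}\label{main}
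Let $X$ be a regular Riemann surface and let $Y$ be a hyperbolic Riemann surface. A continuous mapping $h:X\to Y$ is homotopic to a holomorphic mapping if and only if the matrix $\Pk(w)$ is positive semidefinite for some $w$.
\end{tma}

\noindent If $X$ has genus $g$ and $b$ boundary curves, then $G$ has $2g+b-1$ critical points, counting multiplicities, and this is the number of complex unknowns in the condition. There are two for a pair of pants or a once-holed torus.

The condition has a geometric meaning. Suppose that the critical points are simple and normalize $\Pk(w)$ to have ones on the diagonal. Then the entry corresponding to $z,\zeta\in Z$ has modulus
\begin{equation}\label{cosh}
\kappa_w(z,\zeta)=\frac{\cosh\frac12\beta(W(z),W(\zeta))}{\cosh\frac12\beta(z,\zeta)}.
\end{equation}
The minors of order two therefore say that $W$ does not increase distances on $Z$, which implies (\ref{lengths}). Theorem \ref{main} says that the minors of higher order supply everything that is missing from (\ref{lengths}). In particular we get the following answer to J\"oricke's question for regular surfaces.

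\begin{cor}\label{finite}
Let $X$ be regular and assume that $\rho(\Gamma)$ is not abelian. If $h$ is not homotopic to a holomorphic mapping, then there is a finite set of indices such that, for every $w$, the corresponding principal submatrix of $\Pk(w)$ fails to be positive semidefinite.
\end{cor}

\noindent In the opposite direction we obtain two converses to Schwarz's Lemma, in which $X$ may have infinite topological type.

\begin{cor}\label{converse}
Let $X$ be regular and assume that the critical points of $G$ are simple.
\begin{itemize}
\item[$(a)$] If there is $w$ such that $\sum_{\zeta\in Z\setminus\{c_j\}}\kappa_w(c_j,\zeta)\le1$ for every $j$, then $h$ is homotopic to a holomorphic mapping.
\item[$(b)$] Assume that $Z$ is a union of two hyperbolically separated sequences, and that for some $M>0$ and $0<\alpha<1$ each hyperbolic disc of area $A\ge M$ contains at most $A^\alpha$ points of $Z$. Then there is $\varepsilon>0$ such that every $\varepsilon$-Lipschitz mapping from $X$ to any hyperbolic Riemann surface is homotopic to a holomorphic mapping.
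\end{itemize}
\end{cor}

\noindent Pick's theorem alone produces a holomorphic function which is equivariant on $Z$. When $X$ is bordered, $Z$ is a Blaschke sequence, and this function need not be equivariant anywhere else. The substance of Theorem \ref{main} is the next result, which holds for more general targets.

\begin{tma}\label{projection}
Let $X=\D/\Gamma$ be regular, let $\Omega\subset\C^n$ be a bounded convex domain and let $\rho:\Gamma\to\Aut(\Omega)$ be a homomorphism. Let $f:\D\to\Omega$ be a holomorphic mapping such that, for every $\gamma\in\Gamma$ and $c\in Z$,
\begin{equation}\label{hyp}
f(\gamma(z))-\rho(\gamma)(f(z))=O\big(|z-c|^{\nu(c)}\big),\qquad z\to c.
\end{equation}
Then there is an equivariant holomorphic mapping $F:\D\to\Omega$ with $F(0)=f(0)$.
\end{tma}

\noindent We will see that no critical point can be omitted from (\ref{hyp}). Theorem \ref{projection} also decides which monodromies occur for holomorphic families of abelian varieties over $X$.

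\medskip

\noindent When $\rho$ acts by affine maps, Theorem \ref{projection} follows from the linear theory of projections onto automorphic functions, due to F.~Forelli \cite{Fo} and to C.~Earle and A.~Marden \cite{EM}; see also \cite{Po} and \cite{JM}. One forms the translates $f_\gamma=\rho(\gamma)^{-1}\circ f\circ\gamma$ and takes $F=\sum m_\gamma f_\gamma$, where the weights $m_\gamma$ are meromorphic, add up to one, are positive on the boundary and have poles only on $Z$. The poles cancel because of (\ref{hyp}). We use the same weights. The related work on Pick interpolation on Riemann surfaces, such as \cite{Ab} and \cite{Ra}, also takes place in a linear setting.

In our problem $\rho$ preserves no affine structure, so this sum is not equivariant. The hyperbolic center of mass is equivariant, but it is not holomorphic and it requires positive weights. Instead we move all the translates at once by a system of differential equations, in which $f_\gamma$ travels towards the weighted mean computed in its own affine coordinate $\rho(\gamma)$. Three facts make this work. First, the velocities given by different coordinates differ by terms which are quadratic in the differences $f_\gamma-f_\eta$. These terms still vanish on $Z$ after multiplication by a weight, so the system preserves (\ref{hyp}) and never creates a pole. Second, on the boundary the weights are positive and balls are convex in every coordinate, so the solution exists for all time. Third, at the origin all the weight is carried by one translate. This forces the translates to merge near the origin, and hence everywhere.

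\medskip

\noindent Section \ref{s_nec} deals with the necessity in Theorem \ref{main} and with the sharpness of (\ref{hyp}). Section \ref{s_convex} collects the facts on convex domains that we need. Theorem \ref{projection} and its consequences are proved in Section \ref{s_suf}, which ends with remarks on other targets and on surfaces which are not regular.

\section{Necessity.}\label{s_nec}

\subsection{Positivity of the matrix}
We begin by restating the problem in the disc.

\begin{lma}\label{lift}
The mapping $h$ is homotopic to a holomorphic mapping if and only if there is an equivariant holomorphic function $F:\D\to\D$.
\end{lma}

\begin{proof}
A homotopy starting at $h$ lifts to a homotopy of equivariant mappings starting at $\tilde h$. Conversely, moving with constant speed along the geodesic from $\tilde h(z)$ to $F(z)$ gives an equivariant homotopy, which descends to $X$.
\end{proof}

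\noindent We use Pick's theorem in the following form. For finite sets see \cite{Pi} and \cite{Sa}. The general case follows from Montel's theorem.

\begin{tmaA}
Let $Z$ be a nonempty discrete subset of $\D$ with multiplicities $\nu$, and let $W$ be a holomorphic function from a neighborhood of $Z$ to $\D$. There is a holomorphic $f:\D\to\D$ such that $f-W$ vanishes to order at least $\nu(c)$ at each $c\in Z$ if and only if the matrix (\ref{pick}) is positive semidefinite.
\end{tmaA}

\noindent If $F$ is as in Lemma \ref{lift} and $w_j$ is its jet at $c_j$, we may take $W=F$. So $\Pk(w)$ is positive semidefinite, and the necessity in Theorem \ref{main} is proved.

\subsection{Every critical point is needed}
We recall Myrberg's formula: the Green function of a surface, lifted to the universal covering, is the sum of the Green functions of the covering with poles at the points of the fiber. In particular
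\begin{equation}\label{myrberg}
G\circ\pi=-\log|B|,
\end{equation}
where $B$ is the Blaschke product whose zeros are the orbit of the origin. The extremal property used in the next proof comes from the work of H.~Widom \cite{Wi}.

\begin{prop}
Let $X$ be the interior of a compact bordered surface and let $\Omega=\D$. Theorem \ref{projection} becomes false if the exponent $\nu$ in (\ref{hyp}) is lowered by one on any single orbit.
\end{prop}

\begin{proof}
Let $\Pi$ be the Blaschke product with zeros $Z$ and multiplicities $\nu$. By Myrberg's formula $|\Pi|$ is a function on $X$ which tends to $1$ at the boundary. Hence $\Pi\circ\gamma=\chi(\gamma)\Pi$ for a unimodular character $\chi$. Let $\rho(\gamma)$ be multiplication by $\chi(\gamma)$.

If $F:\D\to\D$ is holomorphic and equivariant, then $(F/\Pi)\,\partial G$ is a meromorphic differential on $X$ with no pole other than $p$. By the residue theorem, for small $t$ the number $F(0)/\Pi(0)$ is an average of $F/\Pi$ over $\{G=t\}$. Letting $t\to0$ we get $|F(0)|\le|\Pi(0)|$.

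Now let $B_1$ be the Blaschke product with simple zeros on the chosen orbit and let $|B_1(0)|<\lambda<1$. The function $f=\lambda\Pi/B_1$ satisfies (\ref{hyp}) with the lowered exponent, but $|f(0)|>|\Pi(0)|$.
\end{proof}

\section{Convex Domains.}\label{s_convex}

\noindent Let $\Omega\subset\C^n$ be a bounded convex domain. Only the case $\Omega=\D$ is needed for Theorem \ref{main}. Let
$$d(a,b)=\sup\{\beta(\phi(a),\phi(b)):\ \phi:\Omega\to\D\text{ holomorphic}\}$$
be the Carath\'eodory distance. It is continuous, it is preserved by $\Aut(\Omega)$, and $d(u(z),u(z'))\le\beta(z,z')$ for every holomorphic $u:\D\to\Omega$. By a theorem of L.~Lempert \cite{Le} it coincides with the Kobayashi distance. The following is a standard consequence (see \cite[Chapters 2.3 and 2.6]{Aba}).

\begin{lmaB}
The closed balls of $(\Omega,d)$ are compact convex sets.
\end{lmaB}

\noindent The next two facts are also well known, and their proofs are short.

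\begin{lma}\label{subh}
If $u,v$ are holomorphic mappings from a plane domain to $\Omega$, then $\log\cosh\frac12d(u,v)$ is subharmonic.
\end{lma}

\begin{proof}
The function is continuous, so by the definition of $d$ we may assume that $\Omega=\D$. Then it equals
$$\log|1-u\bar v|-\tfrac12\log(1-|u|^2)-\tfrac12\log(1-|v|^2).$$
Applying $\partial^2/\partial z\partial\bar z$ we obtain
$$\frac{|u'|^2}{2(1-|u|^2)^2}+\frac{|v'|^2}{2(1-|v|^2)^2}-\Rea\frac{u'\,\overline{v'}}{(1-u\bar v)^2},$$
which is nonnegative because $|1-u\bar v|^2\ge(1-|u|^2)(1-|v|^2)$.
\end{proof}

\begin{lma}\label{disc}
If $x,y\in\Omega$, $\lambda\in\C$ and $|\lambda|<(1+e^{d(x,y)})^{-1}$, then $x+\lambda(y-x)\in\Omega$.
\end{lma}

\begin{proof}
Suppose that $x_0=x+\lambda(y-x)$ lies on $\partial\Omega$. There is a complex affine function $\phi$ with $\phi(x_0)=0$ and $\Rea\phi>0$ on $\Omega$, and then $1/\lambda=1-\phi(y)/\phi(x)$. The hyperbolic metric $|d\zeta|/\Rea\zeta$ of the right half plane dominates $|d\zeta|/|\zeta|$, so $|\phi(y)/\phi(x)|\le e^{d(x,y)}$. Hence $|\lambda|\ge(1+e^{d(x,y)})^{-1}$.
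\end{proof}

\noindent For $A\in\Aut(\Omega)$ and $a,b\in\Omega$ define
$$V_A(a,b)=A'(a)^{-1}\big(A(b)-A(a)\big).$$
This is the initial velocity of the path from $a$ to $b$ which is straight in the coordinate $A$. For instance, if $A$ is an automorphism of $\D$ vanishing at $\xi$, then $V_A(a,b)=(b-a)(1-\bar\xi a)/(1-\bar\xi b)$. It is essential that the estimates below do not depend on $A$.

\begin{lma}\label{velocity}
\begin{itemize}
\item[$(a)$] We have $V_A(a,b)=b-a+Q_A(a,b)[b-a]$, where $Q_A(a,b)$ is a quadratic form with values in $\C^n$ which depends holomorphically on $(a,b)$. If $L\subset\Omega$ is compact and convex, then $V_A$ and $Q_A$ are bounded and Lipschitz on $L\times L$, with constants independent of $A$.
\item[$(b)$] Let $\Delta$ be a closed ball of $(\Omega,d)$, let $x\in\C^n$ and let $\hat x$ be the point of $\Delta$ closest to $x$ in the euclidean distance. Then $\Rea\langle V_A(\hat x,b),x-\hat x\rangle\le0$ for every $b\in\Delta$.
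\end{itemize}
\end{lma}

\begin{proof}
Consider the mapping
$$\alpha(\lambda)=A^{-1}\big(A(a)+\lambda(A(b)-A(a))\big).$$
By Lemma \ref{disc} it is holomorphic for $|\lambda|<(1+e^{d(a,b)})^{-1}$, with values in $\Omega$, and $\alpha'(0)=V_A(a,b)$. So Cauchy's estimate gives
$$|V_A(a,b)|\le(1+e^{d(a,b)})\diam\Omega.$$
Therefore the holomorphic mappings $V_A$, and all their derivatives, are bounded on compact subsets of $\Omega\times\Omega$ uniformly in $A$. The mapping $b\mapsto V_A(a,b)$ vanishes at $b=a$ and its differential there is the identity. Hence $(a)$ follows from Taylor's formula with integral remainder.

To prove $(b)$ take $a=\hat x$. The set $A(\Delta)$ is a ball, so it is convex by Lemma B. Hence $\alpha(\lambda)\in\Delta$ for $0\le\lambda\le1$. Since $\Delta$ is convex as well, $\Rea\langle\alpha(\lambda)-\hat x,x-\hat x\rangle\le0$. Now divide by $\lambda$ and let $\lambda\to0$.
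\end{proof}

\section{Sufficiency.}\label{s_suf}

\noindent The first five subsections contain the proof of Theorem \ref{projection}. Write $\iota$ for the identity of $\Gamma$ and set $f_\gamma=\rho(\gamma)^{-1}\circ f\circ\gamma$, so that $f_\iota=f$. By (\ref{hyp}), $f_\gamma-f$ vanishes to order at least $\nu(c)$ at each $c\in Z$. We also have
\begin{equation}\label{translates}
f_\gamma\circ\sigma=\rho(\sigma)\circ f_{\gamma\sigma},\qquad\gamma,\sigma\in\Gamma.
\end{equation}

\subsection{Reduction to a compact subsurface}\label{s_red}
Let $t>0$ be a regular value of $G$ and let $X_t=\{G>t\}$. By the maximum principle every component of $X_t$ contains $p$. So $X_t$ is the interior of a connected compact surface with analytic boundary, and its Green function is $G-t$. Let $U$ be the component of $\pi^{-1}(X_t)$ containing the origin, let $K$ be its closure in $\D$ and let $\Gamma_t$ be its stabilizer in $\Gamma$. By (\ref{myrberg}), $U$ is a component of $\{|B|<e^{-t}\}$, so it is simply connected. Thus $\pi:U\to X_t$ is a universal covering with group $\Gamma_t$.

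\begin{prop}\label{compact}
There is a holomorphic mapping $F_t:U\to\Omega$ such that $F_t(0)=f(0)$ and $F_t\circ\sigma=\rho(\sigma)\circ F_t$ for all $\sigma\in\Gamma_t$.
\end{prop}

\noindent This implies Theorem \ref{projection}. Indeed, let $t\to0$ through regular values. The domains $U$ exhaust $\D$, and each $\sigma\in\Gamma$ belongs to $\Gamma_t$ as soon as $\sigma(0)\in U$. If $U$ contains the disc $\{|z|<r\}$, then $d(F_t(z),f(0))\le\beta(0,z/r)$ on that disc. By Montel's theorem and Lemma B, some sequence of the $F_t$ converges locally uniformly to a holomorphic mapping $F:\D\to\Omega$, which has the required properties.

\medskip

\noindent From now on $t$ is fixed and all indices run over $\Gamma_t$. Since $K/\Gamma_t$ is compact, we can choose $r<1$ such that the translates of $K\cap\{|z|<r\}$ by $\Gamma_t$ cover $K$, and such that no point of $Z$ has modulus $r$. Put $K_0=K\cap\{|z|\le r\}$. The finitely many points of $Z\cap K_0$ are interior points of $K_0$. Let
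$$q(z)=\prod_{c\in Z\cap K_0}(z-c)^{\nu(c)},$$
and let $A(K_0)$ be the space of continuous functions on $K_0$ which are holomorphic in its interior, with the supremum norm.

Fix any $c\in Z$. Since all the $f_\gamma$ take the same value at $c$, we have $d(f_\gamma(z),f_\eta(z))\le2\beta(z,c)$. By (\ref{translates}) the supremum
$$R=\sup\{d(f_\gamma(z),f_\eta(z)):\ z\in K,\ \gamma,\eta\in\Gamma_t\}$$
does not change if $z$ is restricted to $K_0$. Hence $R<\infty$.

\subsection{A partition of unity}
Let $g_U$ be the Green function of $U$ with pole at the origin. Myrberg's formula for $X_t$ reads
\begin{equation}\label{sum}
G\circ\pi-t=\sum_\eta g_U\circ\eta\qquad\text{on }U.
\end{equation}
Each term vanishes on the analytic curves which form $K\setminus U$, and extends harmonically across them. Define
$$m_\eta=\frac{\partial(g_U\circ\eta)/\partial z}{\partial(G\circ\pi)/\partial z}.$$
These are the weights of the linear theory mentioned in the Introduction. We verify the properties that will be used.

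\begin{lma}\label{weights}
The functions $m_\eta$ are holomorphic near each point of $K\setminus Z$, and
\begin{itemize}
\item[$(a)$] $qm_\eta\in A(K_0)$ and $\sum_\eta\|qm_\eta\|_\infty<\infty$;
\item[$(b)$] $m_\eta\circ\sigma=m_{\eta\sigma}$, and $\sum_\eta m_\eta=1$ on $K\setminus Z$, the series being absolutely convergent;
\item[$(c)$] $m_\eta\ge0$ on $K\setminus U$;
\item[$(d)$] $m_\iota(0)=1$, and $m_\eta(0)=0$ for $\eta\ne\iota$.
\end{itemize}
\end{lma}

\begin{proof}
In $K$ the denominator vanishes exactly on $Z$, with multiplicities $\nu$, and it has simple poles on the orbit of the origin. The numerator has one simple pole, at $\eta^{-1}(0)$, with the same residue. This gives the first assertion, the first half of $(a)$, and $(d)$.

Next, each point of $K$ has a neighborhood $N$ in $K$ such that
$$\sum_\eta\sup_N|\nabla(g_U\circ\eta)|<\infty,$$
once we omit the term, if any, which has its pole at that point. At points of $U$ this follows from (\ref{sum}) and Harnack's inequality. At a point of $K\setminus U$ take a conformal coordinate $\zeta$, vanishing at the point, with $\Ima\zeta=G\circ\pi-t$. A positive harmonic function $v$ in the half disc $\{|\zeta|<\epsilon,\ \Ima\zeta>0\}$ which vanishes on the diameter satisfies $|\nabla v|\le C(\epsilon)v(i\epsilon/2)$ for $|\zeta|\le\epsilon/2$, by the Poisson formula. So (\ref{sum}) applies again.

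This proves $(a)$ and allows us to differentiate (\ref{sum}) term by term. Together with the chain rule this gives $(b)$. Finally, $g_U\circ\eta$ and $G\circ\pi-t$ both vanish on $K\setminus U$ and are positive in $U$. Hence their gradients point in the same direction on $K\setminus U$, which is $(c)$.
\end{proof}

\subsection{A system of differential equations}
Write $V_\gamma=V_{\rho(\gamma)}$ and $Q_\gamma=Q_{\rho(\gamma)}$. For each $z\in K\setminus Z$ consider the system
\begin{equation}\label{system}
\frac{du_\gamma}{ds}=\sum_\eta m_\eta(z)V_\gamma(u_\gamma,u_\eta),\qquad u_\gamma(0)=f_\gamma(z),\qquad\gamma\in\Gamma_t.
\end{equation}
We only admit solutions which, on each compact interval of time, stay in a compact subset of $\Omega$ independent of $\gamma$. By Lemma \ref{velocity}$(a)$ and Gronwall's inequality there is at most one such solution. Since the weights add up to one, the equations can also be written as
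\begin{equation}\label{affine}
\frac{d}{ds}\,\rho(\gamma)(u_\gamma)=\sum_\eta m_\eta(z)\,\rho(\gamma)(u_\eta)-\rho(\gamma)(u_\gamma).
\end{equation}
From (\ref{affine}), (\ref{translates}) and Lemma \ref{weights}$(b)$ we see that if $(u_\gamma)_\gamma$ is the solution at $z$, then $(\rho(\sigma)(u_{\gamma\sigma}))_\gamma$ is the solution at $\sigma(z)$. That is,
\begin{equation}\label{covariance}
u_\gamma(s,\sigma(z))=\rho(\sigma)\big(u_{\gamma\sigma}(s,z)\big).
\end{equation}

\medskip

\noindent The coefficients of (\ref{system}) have poles on $Z$. We now show that the solution does not. Let $\F$ be the space of bounded families $u=(u_\gamma)$ in $A(K_0)^n$ such that $u_\gamma-u_\iota$ is divisible by $q$ for every $\gamma$, with the norm $\sup_\gamma\|u_\gamma\|_\infty$. Write
$$v_\gamma=(u_\gamma-u_\iota)/q.$$
The maximum principle on small discs around the zeros of $q$ gives $\|v_\gamma\|_\infty\le C\|u_\gamma-u_\iota\|_\infty$. So $\F$ is a Banach space and $u\mapsto(v_\gamma)$ is a bounded linear map. For a compact convex set $L\subset\Omega$ let $\F(L)$ consist of the families in $\F$ with all their values in $L$. The union $\mathcal O$ of the sets $\F(L)$ is open in $\F$. It contains $(f_\gamma)$, by (\ref{hyp}) and because $R<\infty$.

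\begin{lma}\label{field}
The right hand side of (\ref{system}) defines a mapping $\mathcal V:\mathcal O\to\F$ which is bounded and Lipschitz on each $\F(L)$.
\end{lma}

\begin{proof}
By Lemma \ref{velocity}$(a)$ and Lemma \ref{weights}$(b)$, on $K_0\setminus Z$ we have
\begin{equation}\label{expansion}
\mathcal V(u)_\gamma=\sum_\eta m_\eta u_\eta-u_\gamma+\sum_\eta m_\eta Q_\gamma(u_\gamma,u_\eta)[u_\eta-u_\gamma].
\end{equation}
Substituting $u_\gamma=u_\iota+qv_\gamma$, this becomes
$$\mathcal V(u)_\gamma=\sum_\eta(qm_\eta)v_\eta-qv_\gamma+q\sum_\eta(qm_\eta)\,Q_\gamma(u_\gamma,u_\eta)[v_\eta-v_\gamma].$$
By Lemma \ref{weights}$(a)$ both series converge in $A(K_0)^n$. The first term does not depend on $\gamma$, and the other two are divisible by $q$. Hence $\mathcal V(u)\in\F$. The estimates follow from the same formula and the uniform bounds in Lemma \ref{velocity}$(a)$.
\end{proof}

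\noindent By Picard's theorem the equation $du/ds=\mathcal V(u)$, $u(0)=(f_\gamma)$, has a solution in $\mathcal O$ on a maximal interval $[0,s^*)$. Its value at each $z\in K_0\setminus Z$ solves (\ref{system}). So (\ref{covariance}) holds whenever $z$ and $\sigma(z)$ lie in $K_0\setminus Z$. By continuity it also holds when they lie in $K_0\cap Z$, since these are interior points of $K_0$.

We may therefore use (\ref{covariance}) to extend $u_\gamma(s,\cdot)$ to all of $K$. By the choice of $r$ the extension is continuous on $K$ and holomorphic in $U$. It satisfies (\ref{covariance}) on $K$, and it solves (\ref{system}) at each point of $K\setminus Z$.

\subsection{Existence for all time}

\begin{lma}\label{apriori}
We have $d(u_\gamma(s,z),f(z))\le R$ for all $\gamma\in\Gamma_t$, $z\in K$ and $0\le s<s^*$. Consequently $s^*=\infty$.
\end{lma}

\begin{proof}
First let $z\in K\setminus U$. Here we use the usual argument for invariant convex sets. Let $\Delta$ be the closed ball with center $f(z)$ and radius $R$. It contains all the initial values $f_\gamma(z)$. With the notation of Lemma \ref{velocity}$(b)$, put
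$$\tau(s)=\sup_\gamma|u_\gamma(s,z)-\hat u_\gamma(s,z)|.$$
On a compact interval of time, Lemma \ref{velocity}$(a)$ gives
$$|V_\gamma(u_\gamma,u_\eta)-V_\gamma(\hat u_\gamma,\hat u_\eta)|\le C\tau,$$
with $C$ independent of $\gamma$ and $\eta$. The weights at $z$ are nonnegative and add up to one. So, by Lemma \ref{velocity}$(b)$,
$$\frac{d}{ds}|u_\gamma-\hat u_\gamma|^2=2\sum_\eta m_\eta(z)\Rea\langle V_\gamma(u_\gamma,u_\eta),u_\gamma-\hat u_\gamma\rangle\le2C\tau^2.$$
Thus $\tau(s)^2\le2C\int_0^s\tau^2$, and $\tau$ vanishes identically. This proves the estimate on $K\setminus U$.

Now fix $\gamma$ and $s$, and let
$$\psi(z)=\max\Big\{0,\ \log\cosh\tfrac12d(u_\gamma(s,z),f(z))-\log\cosh\tfrac12R\Big\}$$
for $z\in U$, and $\psi=0$ on $\D\setminus U$. By Lemma \ref{subh} and the first part of the proof, $\psi$ is continuous and subharmonic in $\D$. It is also bounded. Indeed, for $z\in K_0$ and $\sigma\in\Gamma_t$, (\ref{translates}) and (\ref{covariance}) give
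$$d\big(u_\gamma(s,\sigma(z)),f(\sigma(z))\big)=d\big(u_{\gamma\sigma}(s,z),f_\sigma(z)\big),$$
and the points on the right lie in a compact subset of $\Omega$ independent of $z$ and $\sigma$. Since $|B|<e^{-t}$ on $U$ and $B$ is a Blaschke product, almost every radius eventually stays outside $U$. So $\psi$ has radial limit zero almost everywhere. Majorizing $\psi$ by its Poisson integrals over circles and using dominated convergence, we get $\psi=0$. This is the estimate.

By Lemma B the solution thus remains in $\F(L)$ for one compact convex set $L\subset\Omega$. Lemma \ref{field}, applied to a slightly larger set, shows that it can be continued from any time for a fixed positive time. Hence $s^*=\infty$.
\end{proof}

\subsection{Convergence}
Let
$$\theta(s,z)=\sup_{\gamma,\eta}|u_\gamma(s,z)-u_\eta(s,z)|.$$
We claim that $\theta(s,z)\to0$ as $s\to\infty$ for all $z$ near the origin.

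Consider first $z=0$, which is not in $Z$. By Lemma \ref{weights}$(d)$ the system (\ref{affine}) can be solved explicitly there. We get $u_\iota(s,0)=f(0)$ and
$$u_\gamma(s,0)=\rho(\gamma)^{-1}\big(x+e^{-s}(y-x)\big),$$
where $x=\rho(\gamma)(f(0))$ and $y=\rho(\gamma)(f_\gamma(0))$. Since $d(x,y)\le R$, Lemma \ref{disc} shows that $\lambda\mapsto\rho(\gamma)^{-1}(x+\lambda(y-x))$ maps the disc $|\lambda|<(1+e^R)^{-1}$ into $\Omega$. By Schwarz's Lemma,
$$|u_\gamma(s,0)-f(0)|\le(1+e^R)e^{-s}\diam\Omega$$
whenever $e^s>1+e^R$. Hence $\theta(s,0)\to0$.

Now take a closed disc $D$ centered at the origin and contained in $(U\cap K_0)\setminus Z$. The sum $\sum|m_\eta|$ is bounded on $D$. By (\ref{expansion}), Lemma \ref{apriori} and Lemma \ref{velocity}$(a)$, there is $C>0$ such that
$$\Big|\frac{d}{ds}(u_\gamma-u_\eta)+(u_\gamma-u_\eta)\Big|\le C\theta^2$$
for all $z\in D$, $s\ge0$ and $\gamma,\eta\in\Gamma_t$. Therefore
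\begin{equation}\label{decay}
e^s\theta(s,z)\le e^{s_0}\theta(s_0,z)+C\int_{s_0}^se^{\lambda}\theta(\lambda,z)^2\,d\lambda,\qquad s\ge s_0.
\end{equation}
Choose $s_0$ with $\theta(s_0,0)<1/(4C)$. The functions $u_\gamma(s_0,\cdot)$ are uniformly bounded, hence equicontinuous at the origin. So $\theta(s_0,z)<1/(2C)$ on a smaller disc $D'$ centered at the origin. Let $z\in D'$. As long as $\theta(\cdot,z)\le1/(2C)$, inequality (\ref{decay}) and Gronwall's inequality give
$$\theta(s,z)\le e^{-(s-s_0)/2}\,\theta(s_0,z).$$
Since $\theta(\cdot,z)$ is continuous, it never reaches the value $1/(2C)$, and the estimate holds for all $s\ge s_0$. The claim is proved.

\medskip

\noindent Choose $s_k\to\infty$ such that $u_\iota(s_k,\cdot)$ converges locally uniformly in $U$, and call the limit $F_t$. It takes values in $\Omega$ by Lemma \ref{apriori}, and $F_t(0)=f(0)$. For $\sigma\in\Gamma_t$ and $z\in D'$ the claim gives $u_\sigma(s_k,z)\to F_t(z)$. So by (\ref{covariance}),
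$$F_t(\sigma(z))=\lim_k\rho(\sigma)\big(u_\sigma(s_k,z)\big)=\rho(\sigma)(F_t(z)).$$
Since $U$ is connected, this identity holds throughout $U$. Proposition \ref{compact}, and with it Theorem \ref{projection}, is proved.

\subsection{Holomorphic mappings in a homotopy class}

\begin{proof}[Proof of the sufficiency in Theorem \ref{main}]
If $\Pk(w)$ is positive semidefinite, Theorem A provides a holomorphic $f:\D\to\D$ which agrees with $W$ on $Z$, counting multiplicities. Since $W$ is equivariant, $f$ satisfies (\ref{hyp}). Now apply Theorem \ref{projection} and Lemma \ref{lift}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
Suppose that there is no such set of indices, and exhaust $Z$ by finite sets $Z_k$. By Theorem A there are holomorphic functions $g_k:\D\to\D$, each of which agrees on $Z_k$, counting multiplicities, with an equivariant germ. For fixed $\gamma$ and $c$, the function $g_k$ then satisfies (\ref{hyp}) when $k$ is large. In particular
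$$\beta\big(g_k(c),\rho(\gamma)(g_k(c))\big)\le\beta(c,\gamma(c)).$$
A subsequence converges locally uniformly to a function $f$ with $|f|\le1$. If $f$ were a unimodular constant, the last inequality would show that this constant is fixed by every $\rho(\gamma)$. This is impossible, because a Fuchsian group which fixes a point of the circle is cyclic. So $f$ maps $\D$ to $\D$ and satisfies (\ref{hyp}). By Theorem \ref{projection} and Lemma \ref{lift}, $h$ is homotopic to a holomorphic mapping, contrary to the assumption.
\end{proof}

\noindent For the last corollary we use a result of P.~Menal Ferrer, N.~Monreal Gal\'an and A.~Nicolau \cite[Theorem 1]{MMN}.

\begin{tmaC}
If a discrete set $Z\subset\D$ satisfies the two assumptions in Corollary \ref{converse}$(b)$, there is $\varepsilon>0$ such that every $\varepsilon$-Lipschitz mapping $(Z,\beta)\to(\D,\beta)$ extends to a holomorphic selfmapping of $\D$.
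\end{tmaC}

\begin{proof}[Proof of Corollary \ref{converse}]
The function $\kappa_w$ in (\ref{cosh}) is invariant under $\Gamma$. So the assumption in $(a)$ says that every row of the normalized Hermitian matrix $\Pk(w)$ is diagonally dominant. Such a matrix is positive semidefinite, and Theorem \ref{main} applies.

To prove $(b)$, take $\varepsilon$ from Theorem C. If $h$ is $\varepsilon$-Lipschitz for the hyperbolic metrics, then so is $\tilde h$. Hence its restriction to $Z$ extends to a holomorphic $f:\D\to\D$, and $f$ satisfies (\ref{hyp}). We conclude by Theorem \ref{projection} and Lemma \ref{lift}.
\end{proof}

\subsection{Remarks.}
Let $\Omega$ be the open unit ball of the rectangular matrices of a given size, or of the symmetric square matrices, in the operator norm. Assume for simplicity that the critical points are simple. Theorem A holds for matrix values with $I-W(z)W(\zeta)^*$ in the numerator (see \cite{AM}). In the symmetric case one replaces a solution $f$ by $(f+f^T)/2$. So by Theorem \ref{projection} a homomorphism $\rho:\Gamma\to\Aut(\Omega)$ admits an equivariant holomorphic mapping if and only if the corresponding block matrix $\Pk(w)$ is positive semidefinite for some $w_j\in\Omega$. This extends Theorem \ref{main} to complex hyperbolic targets. The ball of symmetric matrices is the Siegel space, so it also characterizes the homomorphisms $\pi_1(X)\to\operatorname{Sp}(2n,\mathbb Z)$ which are monodromies of holomorphic families of principally polarized abelian varieties over $X$.

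\medskip

\noindent Finally we consider hyperbolic surfaces $X$ which are not regular. If $X$ has no Green function, as happens when it has finite area, the orbits of $\Gamma$ are not Blaschke sequences. A holomorphic selfmapping of $\D$ which is equivariant on one orbit is then equivariant everywhere, so Theorem \ref{main} holds trivially with any one orbit in place of $Z$.

An arbitrary open $X$ is exhausted by interiors $X_k\ni p$ of compact bordered subsurfaces whose fundamental groups inject into that of $X$. Identify the component of $\pi^{-1}(X_k)$ containing the origin with $\D$, by a conformal map fixing the origin. Then $h$ is homotopic to a holomorphic mapping if and only if there is $w_0\in\D$ with the following property: for each $k$, the matrix $\Pk(w)$ of $X_k$, enlarged by the node $0$ with the value $w_0$, is positive semidefinite for some $w$. The necessity follows from Theorem A. For the sufficiency, Theorems A and \ref{projection} give equivariant mappings with the value $w_0$ at the origin, and we pass to a limit as in Subsection \ref{s_red}. Thus for the remaining surfaces, such as those with both cusps and boundary curves, we obtain a sequence of matrix conditions rather than a single one.

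\end{document}
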